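\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\Wo}{\mathring{W}^m_2}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill$\Box$\vskip 0.08in}
\newcommand{\bcite}[1]{{\bf\cite{#1}}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}{Definition}[section]

\begin{document}

\title{Positivity of Green's function in rough domains for higher order
elliptic operators with rough coefficients
\thanks{{\it Math Subject Classification.} Primary: 35J40, 35J08, 35B09.
Secondary: 31B30, 35P15.
\newline
{\it Key words}: polyharmonic operator, clamped plate, Green's function,
positivity, mean oscillation, VMO, Lipschitz and Reifenberg flat domains}}
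\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Boggio's theorem, on the positivity of the polyharmonic Green
function of a ball, is stable under perturbations of the boundary and of the
coefficients which are small only in the mean, at each scale. The order and the
dimension are arbitrary. The coefficients are real and measurable, and the domain
may be Lipschitz with normal close to {\rm VMO}, or merely Reifenberg flat.
Earlier results required at least H\"older closeness of the curvature. In
particular, a clamped regular polygon with sufficiently many sides has a positive
Green function. We also obtain two-sided bounds, and positivity near the diagonal
in every $C^1$ domain.
\end{abstract}

\section{Introduction}

\subsection{Formulation of the main result}

Elliptic equations of order higher than two obey no maximum principle, and it is
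an old question when a non-negative right-hand side must produce a non-negative
solution. T.\,Boggio \bcite{Bo} showed in 1905 that this is so for the
polyharmonic Dirichlet problem in a ball. It fails already in some ellipses.
One is thus led to ask in which sense Boggio's setting may be perturbed without
losing positivity. In all the answers known to us the boundary has to be close to
a sphere in a norm stronger than $C^2$. We show here that {\it neither the
boundary nor the coefficients need any smoothness: it is enough that they be close
to a plane, and in the mean to constants, at all small scales}. The precise
statement requires a few definitions.

Fix integers $n\geq 2$ and $m\geq 1$; the case of interest is $m\geq2$. For a
bounded domain $\Omega\subset\RR^n$ and $R>0$ put
$\rho(X):={\rm dist}\,(X,\RR^n\setminus\Omega)$ and $\rho_R:=\min\{\rho,R\}$.
We study the Dirichlet problem
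\begin{equation}\label{op}
\LL u:=\sum_{|\alpha|,|\beta|\leq m}(-1)^{|\alpha|}
\partial^\alpha(A_{\alpha\beta}\,\partial^\beta u)=f
\quad\mbox{in }\Omega,\qquad u\in\Wo(\Omega),
\end{equation}
with real measurable coefficients. Here $\Wo(\Omega)$ is the closure of
$C_0^\infty(\Omega)$ in the Sobolev space $W^m_2$. We write
$\LL(u,v):=\sum\int_\Omega A_{\alpha\beta}\,\partial^\beta u\,\partial^\alpha v\,dX$,
and let $\LL^\circ$ stand for the terms with $|\alpha|=|\beta|=m$. The norm of
$L_2(E)$ is denoted by $\|\cdot\|_E$. We always assume that, for some $\kappa>0$,
\begin{equation}\label{ell}
\sum_{|\alpha|=|\beta|=m}\|A_{\alpha\beta}\|_{L_\infty(\Omega)}\leq\kappa^{-1},
\qquad\LL^\circ(v,v)\geq\kappa\,\|\nabla_mv\|_\Omega^2,\quad v\in C_0^\infty(\Omega).
\end{equation}
Let ${\mathcal P}$ be the compact set of constant real arrays
$P=(P_{\alpha\beta})_{|\alpha|=|\beta|=m}$ such that
$\sum|P_{\alpha\beta}|\leq\kappa^{-1}$ and
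$\sum P_{\alpha\beta}\,\xi^{\alpha+\beta}=q(\xi)^m\geq\kappa|\xi|^{2m}$
for some positive definite quadratic form $q$. The operator $(-\Delta)^m$ has
coefficients $A^0_{\alpha\beta}=m!/\alpha!$ if $\alpha=\beta$ and $|\alpha|=m$,
and $A^0_{\alpha\beta}=0$ otherwise.

\begin{definition}\label{flat}
The pair $(\Omega,\LL)$ is called $(\delta,R)$-flat if {\rm(\ref{ell})} and the
following conditions hold.

{\rm(a)} For all $Z\in\partial\Omega$ and $0<r\leq R$ there is a unit vector
$\nu=\nu(Z,r)$ such that
$$
\{X\in B(Z,r):(X-Z)\cdot\nu>\delta r\}\subset\Omega\cap B(Z,r)
\subset\{X:(X-Z)\cdot\nu>-\delta r\}.
$$

{\rm(b)} For all $X\in\overline\Omega$ and $0<r\leq R$ there is
$P\in{\mathcal P}$ such that
$$
\sum_{|\alpha|=|\beta|=m}\int_{\Omega\cap B(X,r)}
|A_{\alpha\beta}-P_{\alpha\beta}|\,dY\leq\delta r^n.
$$

{\rm(c)} $|A_{\alpha\beta}|\leq\delta\,\rho_R^{|\alpha|+|\beta|-2m}$ in $\Omega$
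whenever $|\alpha|+|\beta|<2m$.
\end{definition}

Condition (a) is Reifenberg flatness. It holds in Lipschitz domains whose normal
is close to ${\rm VMO}$ (see \S6.2), and it also allows fractal boundaries.
Bounded lower order coefficients satisfy (c) once $R$ is small. When speaking of
the Green function $G(X,Y)$ of (\ref{op}), which is constructed in \S2.3, we
further assume that
\begin{equation}\label{coer}
\LL(v,v)\geq\kappa\|\nabla_mv\|_\Omega^2,\qquad
|\LL(u,v)|\leq\kappa^{-1}\|\nabla_mu\|_\Omega\|\nabla_mv\|_\Omega,
\qquad u,v\in C_0^\infty(\Omega).
\end{equation}
For distinct $X,Y\in\Omega$ set $r(X,Y):=\rho(X)+\rho(Y)+|X-Y|$ and
$$
\Phi(X,Y):=\begin{cases}
|X-Y|^{2m-n}&\mbox{if }n>2m,\\
\log\bigl(2r(X,Y)/|X-Y|\bigr)&\mbox{if }n=2m,\\
r(X,Y)^{2m-n}&\mbox{if }n<2m.
\end{cases}
$$
The estimate we are after is
\begin{equation}\label{main}
C^{-1}\Bigl(\frac{\rho(X)\rho(Y)}{r(X,Y)^2}\Bigr)^{m+\varepsilon}
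\leq\frac{G(X,Y)}{\Phi(X,Y)}\leq
C\Bigl(\frac{\rho(X)\rho(Y)}{r(X,Y)^2}\Bigr)^{m-\varepsilon}.
\end{equation}
For $(-\Delta)^m$ in a ball it holds with $\varepsilon=0$; see \bcite{GS2}.

\begin{theorem}\label{T}
For each $\varepsilon\in(0,1)$ there is $\delta_0=\delta_0(n,m,\kappa,\varepsilon)>0$
such that the following is true for every $(\delta_0,R)$-flat pair
$(\Omega,\LL)$ satisfying {\rm(\ref{coer})}.

{\rm(i)} If ${\rm diam}\,\Omega\leq DR$, then {\rm(\ref{main})} holds for
$0<|X-Y|\leq cR$. The positive constants $c$, $C$ depend only on $n$, $m$,
$\kappa$, $\varepsilon$, $D$.

{\rm(ii)} Let $\Omega_0$ be a ball or, more generally, a bounded $C^\infty$ domain
in which the Green function of $(-\Delta)^m$ is bounded below by a positive
multiple of $d(X)^md(Y)^m$, where $d:={\rm dist}\,(\cdot,\RR^n\setminus\Omega_0)$.
There are $\tau,C>0$, depending only on $n$, $m$, $\kappa$, $\varepsilon$, $R$,
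$\Omega_0$, such that if
\begin{gather}
\{X:d(X)>\tau\}\subset\Omega\subset\{X:{\rm dist}\,(X,\Omega_0)\leq\tau\},
\label{close1}\\
\sum_{|\alpha|,|\beta|\leq m}\int_\Omega|A_{\alpha\beta}-A^0_{\alpha\beta}|\,
\rho_R^{2m-|\alpha|-|\beta|}\,dX\leq\tau,\label{close2}
\end{gather}
then {\rm(\ref{main})} holds for all distinct $X,Y\in\Omega$. In particular,
$G$ is positive.
\end{theorem}

The smallness of $\delta_0$ cannot be dispensed with, and $\varepsilon$ cannot be
taken to be zero. These points are discussed in \S6.3.

\subsection{Some consequences of the theorem and of its proof}

The first consequence is that Boggio's theorem is stable in the Lipschitz norm,
and hence in $C^1$.

\begin{corollary}\label{C1}
There is $\tau=\tau(n,m)>0$ with the following property. Let
$\Omega=\Psi(B(0,1))$, where $\Psi:\RR^n\to\RR^n$ satisfies
$\sup|\Psi-{\rm id}|+{\rm Lip}\,(\Psi-{\rm id})\leq\tau$, and let
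$|A_{\alpha\beta}-A^0_{\alpha\beta}|\leq\tau\rho^{|\alpha|+|\beta|-2m}$ for all
$\alpha,\beta$. Then the Green function of {\rm(\ref{op})} is positive.
In particular, the Green function of $(-\Delta)^m$ is positive in every regular
polygon with sufficiently many sides.
\end{corollary}

We know of no earlier example, for $m\geq2$, of a bounded domain with corners
whose Green function is positive.

For a function $F$ on $\Omega$ or on $\partial\Omega$, let $\{F\}_*$ be the upper
limit, as $r\to0$, of the supremum of its mean oscillations over balls of radius
$r$. This quantity vanishes for $F\in{\rm VMO}$.

\begin{corollary}\label{C2}
Let $\Omega$ be a bounded Lipschitz domain with Lipschitz constant $\leq M$ and
unit normal ${\bf n}$. Suppose that $\LL$ has bounded coefficients and satisfies
{\rm(\ref{ell})}, {\rm(\ref{coer})}, and that its leading coefficients form an
element of ${\mathcal P}$ at almost every point. There is $c=c(n,m,\kappa,M)>0$
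such that if
\begin{equation}\label{vmo}
\{{\bf n}\}_*+\sum_{|\alpha|=|\beta|=m}\{A_{\alpha\beta}\}_*\leq c,
\end{equation}
then $G(X,Y)>0$ whenever $|X-Y|$ is less than a positive number depending only on
$\Omega$ and $\LL$. This applies to $(-\Delta)^m$ in every bounded $C^1$ domain.
\end{corollary}

Next, consider the first eigenvalues of the vibrating and of the buckled clamped
plate,
$$
\mu_j(\Omega):=\min\bigl\{\|\Delta u\|^2_\Omega/\|\nabla_ju\|^2_\Omega:\,
0\neq u\in\mathring{W}^2_2(\Omega)\bigr\},\qquad j=0,1.
$$
Rayleigh (for $j=0$) and P\'olya and Szeg\H{o} (for $j=1$) conjectured that
$\mu_j(\Omega)\geq\mu_j(\Omega^*)$, where $\Omega^*$ is a ball of the same volume.
The first conjecture was proved for $n=2,3$ in \bcite{Na}, \bcite{AB}. Our method
gives both inequalities near the ball, in all dimensions, with no condition on
the curvature.

\begin{corollary}\label{C3}
There is $\delta=\delta(n)>0$ such that for each $R>0$ one can find $\tau>0$ with
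the following property. If $\Omega$ satisfies condition {\rm(a)} of
Definition~{\rm\ref{flat}}, and {\rm(\ref{close1})} with $\Omega_0=B(0,1)$, then
for $j=0,1$ the eigenvalue $\mu_j(\Omega)$ is simple, its eigenfunction has no
zeros in $\Omega$, and $\mu_j(\Omega)\geq\mu_j(\Omega^*)$.
\end{corollary}

\subsection{An overview of earlier work}

Boggio and Hadamard expected the clamped plate to have a positive Green function
in all convex planar domains. Counterexamples were found by R.\,Duffin \bcite{Du}
and P.\,Garabedian \bcite{Ga}, and oscillation near corners was studied in
\bcite{CD}, \bcite{KKM}. The monograph \bcite{GGS} contains a full account.
Positive results have since been sought in response to two questions.

\vskip 0.08in
\noindent{\it Question I.} Under which perturbations of the ball and of the
operator does Green's function stay positive?

\vskip 0.08in
\noindent{\it Question II.} In which domains is it at least positive near the
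diagonal, uniformly up to the boundary?
\vskip 0.08in

For $n=2$, H.-Ch.\,Grunau and G.\,Sweers \bcite{GS1} treated domains close to a
disc in $C^{2m}$, along with smooth perturbations of the leading coefficients.
E.\,Sassone \bcite{Sa} lowered the requirement on the domain to closeness in
$C^{m,\gamma}$. Both papers rely on conformal mappings. Small lower order terms in
a ball of any dimension were handled in \bcite{GS2}. For $m=2$ and $n\geq3$,
Grunau and F.\,Robert \bcite{GR} proved positivity in domains close to a ball in
$C^{4,\gamma}$, and answered Question~II affirmatively for $C^{4,\gamma}$ domains.
Optimal lower bounds in such domains appear in \bcite{GRS}, and L.\,Pulst
\bcite{Pu} extended them to polyharmonic operators in smooth domains. To the best
of our knowledge, both questions have remained open for $C^1$ domains and for
discontinuous leading coefficients, for every $m\geq2$ and $n\geq2$.

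There is a reason for this. The works just cited compare $G$ with a kernel which
vanishes exactly like $\rho^m$ at the boundary. In a $C^1$ domain such a
comparison is in general false, even for $m=1$.

A separate line of research concerns solvability. V.\,Maz'ya, M.\,Mitrea and
T.\,Shaposhnikova \bcite{MMS} proved that the Dirichlet problem for systems of
order $2m$ is well-posed in weighted Sobolev spaces under a condition of the form
(\ref{vmo}). For $W^m_p$ estimates in Reifenberg flat domains see \bcite{DK}.
These results bound solutions from above and carry no information on their sign.
Closer to our \S3 is the asymptotic formula of V.\,Kozlov and Maz'ya \bcite{KM}
for solutions of constant coefficient equations near one point of a boundary with
small Lipschitz constant.

\subsection{Remarks on the proof and the plan of the paper}

As in \bcite{MMS}, a problem of order $2m$ can be
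compared with a constant coefficient problem in a half-space as soon as the normal
and the coefficients have small {\it mean} oscillation. The frozen problem is
allowed to change with the point and with the scale, and no derivative of the
normal is needed. The flattening map of \bcite{MMS} produces lower order terms
of exactly the size permitted in (c), so we admit such terms from the outset.
We also use the interior commutator estimate of that paper, and its bounds for
Gagliardo's extension.

Two further observations turn this comparison into a statement about signs.
First, let $h$ be the $m$-th power of the distance to the approximating plane.
The null-solutions which are close in $L_2$ to a positive multiple of $h$ form a
cone, and this cone is preserved on passing to a smaller scale. The multiple may
drift to zero or to infinity, but it cannot change sign. Second, positivity on a
cone with non-empty interior implies a comparison principle. It allows us to send
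the two arguments of $G$ to the boundary one after the other. As a result,
closeness of Green's {\it operators} in the norm of $L_2$ is enough to control
Green's {\it functions} pointwise.

The use of compactness for one step of an iteration goes back to \bcite{AL} and,
for coefficients of small oscillation, to \bcite{CP}. Perturbative proofs of
boundary Harnack inequalities for second order equations can be found in
\bcite{AS}, \bcite{RT}. Blowing up to Boggio's kernel for the half-space is the
method of \bcite{GR}.

Section~2 collects the basic estimates. The cone is studied in Section~3, and the
passage from operators to kernels is made in Section~4. Section~5 deals with the
interior singularity of $G$. Theorem~\ref{T} and its corollaries are proved in
Section~6.

\section{Null-solutions and Green's function}

\subsection{Background}

Unless stated otherwise, constants depend only on $n$, $m$, $\kappa$,
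$\varepsilon$. All pairs are $(\delta,R)$-flat, with $\delta\leq1/4$ as small as
needed in terms of these parameters. Functions on $\Omega$ are extended by zero.
The transposed operator $\LL^*$ satisfies the same hypotheses as $\LL$.
Flatness persists when $R$ is decreased. The dilation $X\mapsto X/t$, with
$A_{\alpha\beta}$ multiplied by $t^{2m-|\alpha|-|\beta|}$, produces a
$(\delta,R/t)$-flat pair and preserves (\ref{coer}) and (\ref{main}).

Let $Z\in\partial\Omega$ and $r\leq R$. By (a), each of the sets
$B(Z,r)\cap\Omega$ and $B(Z,r)\setminus\Omega$ contains a ball of radius $r/4$.
Moreover, for any unit vector $e$,
\begin{equation}\label{normal}
\Omega\cap B(Z,r)\subset\{X:(X-Z)\cdot e\geq-tr\}
\ \Longrightarrow\ |\nu(Z,r)-e|\leq4\max\{\delta,t\}.
\end{equation}
Indeed, if $|\nu-e|>4\delta$, then $X:=Z+\frac r2(\nu-e)/|\nu-e|$ lies in $\Omega$,
and $(X-Z)\cdot e=-r|\nu-e|/4$.

Let $B$ be a ball of radius at most $R$. A {\it null-solution of $\LL$ in $B$} is
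a function $u\in L_2(B)$ such that $\chi u\in\Wo(\Omega)$ for all
$\chi\in C_0^\infty(B)$, and $\LL(u,v)=0$ for all $v\in C_0^\infty(\Omega\cap B)$.

\subsection{Inequalities of Hardy and Caccioppoli type}

Suppose that $w\in W^m_2(B)$, where $B$ has radius $r$, and that $w$ vanishes on
a ball of radius $tr$ contained in $B$. Sobolev's integral representation
(\bcite{Ma}, \S1.1.10) gives, for $j<m$ and almost all $X\in B$,
\begin{equation}\label{sob}
|\nabla_jw(X)|\leq C(t)\int_B\frac{|\nabla_mw(Y)|}{|X-Y|^{n-m+j}}\,dY,
\quad\mbox{whence}\quad
\|\nabla_jw\|_B\leq C(t)\,r^{m-j}\|\nabla_mw\|_B.
\end{equation}
If $w\in C_0^\infty(\Omega)$, $X\in\Omega$ and $\rho(X)\leq R$, we may take
$B=B(X,2\rho(X))$ and $t=1/8$. Then $\rho^{j-m}|\nabla_jw|$ is bounded at $X$ by
a multiple of the Hardy--Littlewood maximal function of $\nabla_mw$
(cf.\ \bcite{Ha}). Consequently, for $w\in\Wo(\Omega)$, $j\leq m$ and
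$0<\ell\leq R$,
\begin{equation}\label{hardy}
\|\rho_\ell^{\,j-m}\nabla_jw\|_\Omega\leq
C\bigl(\|\nabla_mw\|_\Omega+\ell^{j-m}\|\nabla_jw\|_\Omega\bigr).
\end{equation}

\begin{lemma}\label{cacc}
If $u$ is a null-solution in $B(X,r)$ and $0<t<1$, then
$$
\sum_{j\leq m}r^j\|\nabla_ju\|_{B(X,tr)}\leq C(t)\|u\|_{B(X,r)}.
$$
\end{lemma}

\pf Let $r=1$, $B_t:=B(X,t)$ and $1/2\leq s<t<1$. Put $\ell:=t-s$,
$E(t):=\|\nabla_mu\|_{B_t}$ and $N:=\sum_{j<m}\ell^{j-m}\|\nabla_ju\|_{B_t}$.
Choose $\chi,\chi_1\in C_0^\infty(B_t)$ with $\chi=1$ on $B_s$, $\chi_1=1$ near
${\rm supp}\,\chi$, and derivatives of order $j$ bounded by $C\ell^{-j}$.
By (\ref{ell}) and Leibniz's rule,
$$
\kappa E(s)^2\leq\LL^\circ(\chi u,\chi u)\leq\LL^\circ(u,\chi^2u)+CN(E(t)+N).
$$
The equation gives $\LL^\circ(u,\chi^2u)=-(\LL-\LL^\circ)(\chi_1u,\chi^2u)$.
By (c) and (\ref{hardy}), this is at most $C\delta(E(t)+N)^2$. For each
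$\gamma>0$, interpolation yields $N\leq\gamma E(t)+C(\gamma)\ell^{-m}\|u\|_{B_1}$.
Taking $\gamma$ and $\delta$ small, we arrive at
$$
E(s)\leq\tfrac12E(t)+C(t-s)^{-m}\|u\|_{B_1}.
$$
The standard iteration (\bcite{Gi}, Lemma~6.1) removes the first term on the
right. The derivatives of lower order are estimated by interpolation.\qed

\subsection{Interior regularity and the definition of $G$}

\begin{lemma}\label{int}
Let $B_1:=B(0,1)\subset\Omega$ and $R\geq1$. If $u\in W^m_2(B_1,loc)$ and
$\LL u=f\in L_{2n}(B_1)$, then
$$
\|u\|_{C^{1/2}(B_{1/2})}\leq C\bigl(\|u\|_{W^m_2(B_{3/4})}+\|f\|_{L_{2n}(B_1)}\bigr).
$$
For a null-solution in $B_1$ the right-hand side can be replaced by $C\|u\|_{B_1}$.
\end{lemma}

\pf We use Lemma~6.1 of \bcite{MMS}, which reads as follows. Let $1<q<p<\infty$,
and let the ${\rm BMO}$ seminorms of the coefficients of $\LL^\circ$ be at most
$c(n,m,\kappa)(p-1)/p^2$. If, locally, $u\in W^m_q$ and $\LL^\circ u\in W^{-m}_p$,
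then $u\in W^m_p$ locally, and its norm on a smaller set is bounded by the norms
in these two hypotheses.

In $B_{3/4}$ the seminorms in question are at most $C\delta$ by (b), and the lower
order coefficients are bounded by (c). By Sobolev's theorem, $\LL-\LL^\circ$ maps
$W^m_q$ to $W^{-m}_p$ there when $1/p=1/q-1/(2n)$. Thus $n-1$ applications of the
quoted lemma lead from $W^m_2(B_{3/4})$ to $W^m_{2n}(B_{1/2})$, which embeds in
$C^{1/2}$. The last assertion follows from Lemma~\ref{cacc}.\qed

Assume (\ref{coer}). Let $\GG:L_2(\Omega)\to\Wo(\Omega)$ be the solution operator
of (\ref{op}), given by the Lax--Milgram lemma. By Lemma~\ref{int}, for each
$X\in\Omega$ the functional $f\mapsto\GG f(X)$ is bounded on $L_{2n}(\Omega)$.
Hence
\begin{equation}\label{rep}
\GG f(X)=\int_\Omega G(X,Y)f(Y)\,dY
\end{equation}
for a unique $G(X,\cdot)$ in the dual space.

If $f\in L_2$ vanishes in $B(X,t)$, $t\leq\rho_R(X)$, then $|\GG f|$ is bounded on
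$B(X,t/2)$ by a multiple of $\|f\|_\Omega$. Therefore (\ref{rep}) holds for such
$f$ as well. It also follows that $G(X,\cdot)$ is the weak limit in
$L_2(\Omega\setminus B(X,t))$ of $\GG^*\psi_k$, where $\psi_k$ is the indicator of
$B(X,1/k)$ divided by its volume. By Lemma~\ref{cacc}, $G(X,\cdot)$ is then a
null-solution of $\LL^*$ in every ball of radius at most $R$ whose closure does
not contain $X$. We take its representative which is continuous in
$\Omega\setminus\{X\}$.

\subsection{Freezing the boundary and the coefficients}

Let $\Omega_\infty$ be $\RR^n$, a half-space or a bounded $C^\infty$ domain, and
let $U$ be open. We write $\Omega_k\to\Omega_\infty$ in $U$ if every compact subset
of $U\cap\Omega_\infty$ lies in $\Omega_k$, and every compact subset of
$U\setminus\overline{\Omega}_\infty$ misses $\Omega_k$, for all large $k$.

Let $\LL_\infty$ be a homogeneous operator of order $2m$ with constant
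coefficients and symbol $q(\xi)^m$, where $q$ is a positive definite quadratic
form. We write $(\Omega_k,\LL_k)\to(\Omega_\infty,\LL_\infty)$ in $U$ if, in
addition, on compact subsets of $U\cap\Omega_\infty$ the coefficients of $\LL_k$
stay bounded and converge in $L_1$ to those of $\LL_\infty$. They then converge in
$L_2$ too. Hence, if $u_k\to u$ weakly in $W^m_2(U,loc)$,
\begin{equation}\label{weak}
\LL_k(u_k,v)\to\LL_\infty(u,v)\qquad\mbox{for all }v\in C_0^\infty(U\cap\Omega_\infty).
\end{equation}

\begin{lemma}\label{freeze}
Let $(\Omega_k,\LL_k)$ be $(\delta_k,R_k)$-flat, with $\delta_k\to0$. Along a
subsequence the following holds.

{\rm(i)} If $0\in\partial\Omega_k$ and $R_k\geq1$, then $\nu_k(0,1)\to\nu$, and
the pairs converge in $B(0,1)$ to a pair $(\{X\cdot\nu>0\},\LL_\infty)$ with
coefficients in ${\mathcal P}$. If $R_k\to\infty$, they converge in $\RR^n$.

{\rm(ii)} If $\rho_k(0)\to\infty$ and $R_k\to\infty$, the pairs converge in
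$\RR^n$ to a pair $(\RR^n,\LL_\infty)$ with coefficients in ${\mathcal P}$.
\end{lemma}

\pf Let $P_k(T)$ be the array in (b) for the ball $B(0,T)$. Choose the subsequence
so that $P_k(1)$ converges and, in case (i), so does $\nu_k(0,1)$. Let
$1\leq T\leq R_k$. Since $|\Omega_k\cap B(0,1)|\geq c$, we have
$|P_k(T)-P_k(1)|\leq C\delta_kT^n$. In case (i), (\ref{normal}) also gives
$|\nu_k(0,T)-\nu_k(0,1)|\leq4\delta_kT$. The convergence now follows from
(a)--(c).\qed

\section{Positivity of null-solutions up to the boundary}

\subsection{Statement of the result}

For $Z\in\partial\Omega$ and $r\leq R$ put
$$
h_{Z,r}(X):=\bigl((X-Z)\cdot\nu(Z,r)\bigr)_+^m .
$$
Its norm in $L_2(B(Z,r))$ equals $c(n,m)\,r^{m+n/2}$.

\begin{theorem}\label{cone}
There are $\eta\in(0,1)$ and $\delta>0$ such that, for every $(\delta,R)$-flat
pair and every $r\leq R$, the following holds.

{\rm(i)} Let $B=B(X_0,r)\subset\Omega$, and let $u$ be a null-solution in $B$ with
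$\|u-1\|_B\leq\eta\|1\|_B$. Then $1/2\leq u\leq2$ in $B(X_0,r/4)$.

{\rm(ii)} Let $B=B(Z,r)$ with $Z\in\partial\Omega$, and let $u$ be a null-solution
in $B$ with $\|u-h_{Z,r}\|_B\leq\eta\|h_{Z,r}\|_B$. Then
\begin{equation}\label{bd}
\tfrac12\,(\rho/r)^{\varepsilon}\rho^m\leq u\leq2\,(\rho/r)^{-\varepsilon}\rho^m
\qquad\mbox{in }\Omega\cap B(Z,r/4).
\end{equation}
\end{theorem}

The theorem contains a substitute for the boundary Harnack principle. Suppose that
$u$ satisfies the hypothesis of (ii) with $\eta/2$ in place of $\eta$, and let $v$
be any null-solution in $B$. Applying (ii) to $u\pm tv$ we get
$|v|\leq2\eta^{-1}\|v\|_B\|h_{Z,r}\|_B^{-1}\,u$ in $\Omega\cap B(Z,r/4)$.
Mere positivity of $u$ would not suffice for this: when $m\geq2$, both $X_n^m$ and
$X_n^{m+1}$ are positive null-solutions of $(-\Delta)^m$ in a half-space.

\subsection{Passing from one scale to the next}

We first record a property of the frozen problem. Let $\LL_\infty$ have
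coefficients in ${\mathcal P}$, let $|\nu|=1$, and put $h:=(X\cdot\nu)_+^m$ and
$B_t:=B(0,t)$. Suppose that $w\in L_2(B_1)\cap W^m_2(B_1,loc)$ vanishes where
$X\cdot\nu<0$ and solves $\LL_\infty w=0$ where $X\cdot\nu>0$. By the classical
boundary estimates \bcite{ADN}, the $C^{m+1}$ norm of $w$ in the closure of
$B_{7/8}\cap\{X\cdot\nu>0\}$ is at most $C\|w\|_{B_1}$.

All derivatives of $w$ of order less than $m$ vanish on the plane $X\cdot\nu=0$.
So its Taylor polynomial of degree $m$ at a point of this plane is a multiple of
$(X\cdot\nu)^m$. Hence there is $C_0\geq2$ with the following property. If
$\|w\|_{B_1}\leq\eta\|h\|_{B_1}$, then
\begin{equation}\label{half1}
|w|\leq C_0\eta\,h\quad\mbox{in }B_{3/4},
\end{equation}
and for each $Z'$ with $Z'\cdot\nu=0$, $|Z'|\leq1/2$, there is a number $b$ with
\begin{equation}\label{half2}
|b|\leq C_0\eta,\qquad
\|w-bh\|_{B(Z',\theta)}\leq C_0\eta\,\theta\,\|h\|_{B(Z',\theta)},
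\quad0<\theta\leq1/4.
\end{equation}
From now on $\theta:=1/(2C_0)$.

\begin{lemma}\label{step}
For each $0<\eta\leq1/(4C_0)$ there is $\delta>0$ with the following property.
Let $(\Omega,\LL)$ be $(\delta,R)$-flat, $Z\in\partial\Omega$, $r\leq R$, $a>0$,
and let $u$ be a null-solution in $B(Z,r)$ such that
\begin{equation}\label{K}
\|u-ah_{Z,r}\|_{B(Z,r)}\leq\eta\,a\,\|h_{Z,r}\|_{B(Z,r)}.
\end{equation}

{\rm(i)} For every $Z'\in\partial\Omega\cap B(Z,r/2)$ there is $a'$ with
$|a'-a|\leq C_0\eta a$ such that {\rm(\ref{K})} holds with $(Z',\theta r,a')$ in
place of $(Z,r,a)$.

{\rm(ii)} If $X\in\Omega\cap B(Z,r/4)$ and $\rho(X)\geq\theta r/4$, then
$a\rho(X)^m/2\leq u(X)\leq2a\rho(X)^m$.
\end{lemma}

\pf We may take $Z=0$ and $r=a=1$. Suppose that the lemma fails for pairs with
$\delta_k\to0$ and null-solutions $u_k$. Pass to a subsequence as in
Lemma~\ref{freeze}(i). By Lemmas~\ref{cacc} and~\ref{int} we may also assume that
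$u_k\to u$ weakly in $W^m_2(B_1,loc)$, strongly in $L_2(B_1,loc)$, and locally
uniformly in $B_1\cap\{X\cdot\nu>0\}$.

The limit $u$ vanishes where $X\cdot\nu<0$. By (\ref{weak}), it solves
$\LL_\infty u=0$ where $X\cdot\nu>0$. The same is true of $h$. Since
$\|u-h\|_{B_1}\leq\eta\|h\|_{B_1}$, the estimates (\ref{half1})--(\ref{half2})
apply to $w:=u-h$.

Suppose that (i) fails at points $Z_k'\to Z'$. Then $Z'\cdot\nu=0$ and
$|Z'|\leq1/2$. By (\ref{normal}),
$|\nu_k(Z_k',\theta)-\nu_k(0,1)|\leq8\delta_k/\theta$, so that
$h_{Z'_k,\theta}\to h$ locally uniformly. With $a':=1+b\geq3/4$, (\ref{half2})
gives
$$
\|u-a'h\|_{B(Z',\theta)}\leq\tfrac12\eta\,\|h\|_{B(Z',\theta)}
<\eta\,a'\,\|h\|_{B(Z',\theta)}.
$$
The strict inequality persists for $u_k$ and $h_{Z_k',\theta}$ on
$B(Z_k',\theta)$ when $k$ is large. This is a contradiction.

Suppose that (ii) fails at points $X_k\to X$. By (a),
$|\rho_k(X_k)-X_k\cdot\nu_k(0,1)|\leq\delta_k$, whence
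$\rho_k(X_k)\to X\cdot\nu\geq\theta/4$. Therefore $u_k(X_k)/\rho_k(X_k)^m$ tends to
$u(X)/h(X)$. By (\ref{half1}), this limit lies in $[3/4,5/4]$, which is again a
contradiction.\qed

\subsection{Proof of Theorem~\ref{cone}}

For (i), let $r=1$. Lemma~\ref{int} bounds the $C^{1/2}$ norm of $u$ in
$B(X_0,1/2)$ by a constant. Compare $u(X)$ with the mean of $u$ over $B(X,t)$,
where $X\in B(X_0,1/4)$ and $t\leq1/4$. This gives
$|u(X)-1|\leq Ct^{1/2}+C\eta t^{-n/2}$. Choosing first $t$ and then $\eta$ small,
we obtain (i).

Decrease $\eta$ so that $C_0\eta\leq\min\{1/4,1-\theta^\varepsilon\}$, and take
$\delta$ from Lemma~\ref{step}. Let $X\in\Omega\cap B(Z,r/4)$, and let $Z'$ be a
nearest point of $\partial\Omega$ to $X$. Then $|Z'-Z|<r/2$. Denote by $j\geq0$
the least integer with $\rho(X)\geq\theta^{j+1}r/4$. If $j=0$, then (\ref{bd}) at
$X$ follows from Lemma~\ref{step}(ii).

If $j\geq1$, apply Lemma~\ref{step}(i) once to pass from $Z$ to $Z'$, and then
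$j-1$ times with centre $Z'$. We obtain (\ref{K}) for $(Z',\theta^jr,a_j)$, where
$$
\theta^{j\varepsilon}\leq(1-C_0\eta)^j\leq a_j\leq(1+C_0\eta)^j
\leq\theta^{-j\varepsilon}.
$$
By the minimality of $j$ we have $|X-Z'|=\rho(X)<\theta^jr/4$. Hence
Lemma~\ref{step}(ii) applies at this scale and gives
$a_j/2\leq u(X)/\rho(X)^m\leq2a_j$. Since $\theta^j>\rho(X)/r$, this proves
(\ref{bd}).\qed

\section{From Green's operator to Green's function}

\subsection{A lemma in two variables}

The number $\eta$ of Theorem~\ref{cone} is fixed for the rest of the paper.

\begin{definition}
Let $B$ be a ball of radius at most $R$, $0\neq h\in L_2(B)$, $X\in\Omega\cap B$
and $0<p\leq q$. We say that $(B,h)$ controls $\LL$ at $X$ with bounds $(p,q)$ if
$p\leq u(X)\leq q$ for every null-solution $u$ of $\LL$ in $B$ such that
$\|u-h\|_B\leq\eta\|h\|_B$.
\end{definition}

\begin{lemma}\label{tensor}
Assume {\rm(\ref{coer})}, and let $B\cap B'=\emptyset$. Suppose that $(B,h)$
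controls $\LL$ at $X$ with bounds $(p,q)$, and that $(B',h')$ controls $\LL^*$ at
$Y$ with bounds $(p',q')$. If $\lambda>0$ and
\begin{equation}\label{rank}
\Bigl\|\GG g-\lambda h\int_{B'}gh'\Bigr\|_B\leq
\tfrac12\eta^2\lambda\,\|h\|_B\|h'\|_{B'}\|g\|_{B'}
\qquad\mbox{for all }g\in L_2(B'),
\end{equation}
then $\lambda pp'\leq G(X,Y)\leq\lambda qq'$.
\end{lemma}

\pf Let $g\in L_2(B')$ be orthogonal to $h'$, with $\|g\|_{B'}=\|h'\|_{B'}$. Set
$$
u:=\frac{\GG h'}{\lambda\|h'\|^2_{B'}},\qquad
v:=\frac{\GG g}{\lambda\|h'\|^2_{B'}}.
$$
These are null-solutions in $B$. By (\ref{rank}), both $\|u-h\|_B$ and $\|v\|_B$
are at most $\frac12\eta^2\|h\|_B$. Hence $u$ and $u\pm v/\eta$ lie within
$\eta\|h\|_B$ of $h$. It follows that $p\leq u(X)\leq q$ and
$|v(X)|\leq\eta\,u(X)$.

Now put $w:=G(X,\cdot)/(\lambda u(X))$. This is a null-solution of $\LL^*$ in
$B'$. By (\ref{rep}),
$$
\int_{B'}wh'=\|h'\|_{B'}^2,\qquad
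\Bigl|\int_{B'}wg\Bigr|=\|h'\|^2_{B'}\frac{|v(X)|}{u(X)}\leq\eta\|h'\|_{B'}^2 .
$$
Since $g$ was arbitrary, $\|w-h'\|_{B'}\leq\eta\|h'\|_{B'}$. Therefore
$p'\leq w(Y)\leq q'$, and it remains to note that $G(X,Y)=\lambda u(X)w(Y)$.\qed

\subsection{The model problems}

We shall meet three limit pairs $(\Omega_\infty,\LL_\infty)$:
\begin{itemize}
\item[(M1)] $\Omega_\infty=\RR^n$ with $n>2m$;
\item[(M2)] $\Omega_\infty$ is a half-space;
\item[(M3)] $\Omega_\infty=\Omega_0$ is as in Theorem~\ref{T}(ii), and
$\LL_\infty=(-\Delta)^m$.
\end{itemize}
Put $d:={\rm dist}\,(\cdot,\RR^n\setminus\Omega_\infty)$, except in case (M1),
where $d:=1$.

Let $g\in L_2$ have compact support. There is a unique $u=\GG_\infty g$ in
$W^m_2(\RR^n,loc)$ with $\nabla_mu\in L_2(\RR^n)$ which vanishes outside
$\Omega_\infty$, solves $\LL_\infty u=g$ in $\Omega_\infty$ and, in case (M1),
belongs to $L_{2n/(n-2m)}$. Indeed, $C_0^\infty(\Omega_\infty)$ is dense in this
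class for the norm $\|\nabla_mu\|_{\RR^n}$, and the form is coercive by
Plancherel's theorem. In all three cases the kernel of $\GG_\infty$ has the form
\begin{equation}\label{model}
\begin{array}{l}
G_\infty(X,Y)=d(X)^md(Y)^mK(X,Y),\quad\mbox{where $K$ is continuous}\\[2pt]
\mbox{and positive on }\overline\Omega_\infty\times\overline\Omega_\infty
\mbox{ off the diagonal.}
\end{array}
\end{equation}

In case (M3) this follows from the hypothesis on $\Omega_0$, because $G_\infty$ is
smooth up to the boundary off the diagonal and vanishes there to order $m$ in each
variable. In the other two cases a linear change of variables reduces
$\LL_\infty$ to $(-\Delta)^m$. For (M1), $G_\infty$ is then a positive multiple of
$|X-Y|^{2m-n}$. For (M2), Boggio's formula (see \bcite{GGS}, \S2.6) can be written
as
\begin{equation}\label{boggio}
G_\infty(X,Y)=c_{m,n}\,b^m\int_0^1\frac{t^{m-1}\,dt}{(|X-Y|^2+bt)^{n/2}},
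\qquad b=4\,d(X)d(Y),\quad c_{m,n}>0.
\end{equation}
The same formula holds in the unit ball with $b=(1-|X|^2)(1-|Y|^2)$. This shows
that a ball is an admissible $\Omega_0$.

\subsection{Convergent sequences of problems}

Put $\sigma:=\eta^2/10$ and $\hat\rho_k:=\min\{\rho_k,1\}$. In this subsection
$(\Omega_k,\LL_k)$ are $(\delta,R)$-flat with a common $R>0$, and $\delta$ is
small in terms of $n$, $m$, $\kappa$, $\varepsilon$ only. Constants may depend on
the sequences, but not on $k$.

\begin{lemma}\label{frames}
Let $\Omega_k\to\Omega_\infty$ in $\RR^n$, with $\Omega_\infty$ as in
{\rm(M1)--(M3)}, and let $\Omega_k\ni X_k\to\bar X$. For every sufficiently small
$s>0$ there is $C$ such that, for large $k$, one can find balls $B_k$ of radius
$s$, with centres tending to $\bar X$, and functions $h_k$ satisfying
$$
\|h_k\|_{B_k}\geq C^{-1},\qquad\|h_k-d^m\|_{B_k}\leq\sigma\|h_k\|_{B_k},
$$
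for which $(B_k,h_k)$ controls $\LL_k$ and $\LL_k^*$ at $X_k$ with bounds
$\bigl(C^{-1}\hat\rho_k(X_k)^{m+\varepsilon},\,C\hat\rho_k(X_k)^{m-\varepsilon}\bigr)$.
\end{lemma}

\pf If $\bar X\in\Omega_\infty$, take $B_k:=B(\bar X,s)$ and the constant function
$h_k:=d(\bar X)^m$, and use Theorem~\ref{cone}(i).

Otherwise $\bar X\in\partial\Omega_\infty$, and there are points
$Z_k\in\partial\Omega_k$ tending to $\bar X$. Take $B_k:=B(Z_k,s)$ and
$h_k:=h_{Z_k,s}$. The required control is given by Theorem~\ref{cone}(ii).
Let $e$ be the inner unit normal to $\partial\Omega_\infty$ at $\bar X$. Then
$$
d(X)=((X-\bar X)\cdot e)_++O(|X-\bar X|^2),
$$
and for large $k$ we have $\Omega_k\cap B_k\subset\{(X-Z_k)\cdot e\geq-C's^2\}$.
Here $C'$ depends only on $\Omega_\infty$. By (\ref{normal}),
$|\nu_k(Z_k,s)-e|\leq4\max\{\delta,C's\}$. Consequently, for large $k$,
$$
\|h_k-d^m\|_{B_k}\leq\bigl(C(n,m)\,\delta+C(m,\Omega_\infty)\,s\bigr)\|h_k\|_{B_k}.
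$$
It suffices to require that $C(n,m)\delta\leq\sigma/2$ and to take $s$ small.\qed

\begin{proposition}\label{transfer}
Suppose that the pairs $(\Omega_k,\LL_k)$ satisfy {\rm(\ref{coer})} and converge
in $\RR^n$ to one of the pairs {\rm(M1)--(M3)}. Let $X_k,Y_k\in\Omega_k$ converge
to distinct points $\bar X,\bar Y$. Then there is $C$ such that, for large $k$,
$$
C^{-1}\bigl(\hat\rho_k(X_k)\hat\rho_k(Y_k)\bigr)^{m+\varepsilon}\leq G_k(X_k,Y_k)
\leq C\bigl(\hat\rho_k(X_k)\hat\rho_k(Y_k)\bigr)^{m-\varepsilon}.
$$
\end{proposition}

\pf {\tt Step I}: {\it For every ball $U$, $\GG_k\to\GG_\infty$ in the norm of
operators on $L_2(U)$.} For each ball $U'$ and all large $k$ we have
$$
\|u\|_{W^m_2(U')}\leq C(U')\|\nabla_mu\|_{\Omega_k},\qquad u\in\Wo(\Omega_k).
$$
In case (M1) this is Sobolev's inequality. In the other cases it follows from
(\ref{sob}), since $u$ vanishes on a fixed ball outside
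$\overline\Omega_\infty$.

Let $g_k\to g$ weakly in $L_2(U)$, and put $u_k:=\GG_kg_k$. By (\ref{coer}), the
norms $\|\nabla_mu_k\|_{\Omega_k}$ are bounded. Hence every subsequence has a
further subsequence which converges weakly in $W^m_2(\RR^n,loc)$ and strongly in
$L_2(U)$. By (\ref{weak}) and the uniqueness noted in \S4.2, the limit is
$\GG_\infty g$. As $\GG_\infty$ is compact on $L_2(U)$, we conclude that
$\|(\GG_k-\GG_\infty)g_k\|_U\to0$. This proves the claim, because every bounded
sequence in $L_2(U)$ has a weakly convergent subsequence.

\vskip 0.08in
\noindent{\tt Step II}: {\it Verification of} (\ref{rank}).
Put $\lambda:=K(\bar X,\bar Y)>0$. Fix $s<|\bar X-\bar Y|/4$ so small that
Lemma~\ref{frames} applies at both points, and that $|K(X,Y)-\lambda|\leq\sigma\lambda$
for all $X,Y\in\overline\Omega_\infty$ within distance $2s$ of $\bar X$ and
$\bar Y$, respectively. Let $(B_k,h_k)$ and $(B_k',h_k')$ be the resulting pairs.
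By (\ref{model}),
$$
\|G_\infty(X,Y)-\lambda h_k(X)h_k'(Y)\|_{B_k\times B_k'}\leq
\lambda\sigma\bigl((1+\sigma)^2+(1+\sigma)+1\bigr)\|h_k\|_{B_k}\|h_k'\|_{B_k'}.
$$
The factor in front of the norms is at most $4\sigma\lambda$. The norms themselves
are bounded below, and $4\sigma<\eta^2/2$. So Step~I shows that $\GG_k$ satisfies
(\ref{rank}) for large $k$, and Lemma~\ref{tensor} completes the proof.\qed

\section{Green's function near an interior pole}

\subsection{Statement of the result}

\begin{proposition}\label{diag}
There is $\delta>0$ such that for each $D\geq1$ one can find
$\gamma=\gamma(D)\in(0,1/4)$ and $C=C(D)$ with the following property. If
$(\Omega,\LL)$ is $(\delta,R)$-flat and satisfies {\rm(\ref{coer})}, then
$$
C^{-1}\Phi(X,Y)\leq G(X,Y)\leq C\,\Phi(X,Y)
$$
whenever $\rho(Y)\leq DR$ and $0<|X-Y|\leq\gamma\rho_R(Y)$.
\end{proposition}

For such points $\rho(X)$, $\rho(Y)$ and $r(X,Y)$ are comparable, so that this is
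(\ref{main}). It will be important that $\delta$ does not depend on $D$.

\subsection{Proof of Proposition~\ref{diag} for $n>2m$}

In this case all the constants can be taken independent of $D$. Otherwise there
are $(1/k,R_k)$-flat pairs and points with $|X_k-Y_k|\leq\rho_{k,R_k}(Y_k)/k$ at
which the estimate with $C=k$ fails. Translate and dilate so that $Y_k=0$ and
$|X_k|=1$. Then $\rho_k(0)$ and $R_k$ tend to infinity. By
Lemma~\ref{freeze}(ii), a subsequence converges to a pair of type (M1), and we may
assume that $X_k$ converges. Proposition~\ref{transfer} shows that $G_k(X_k,0)$
stays between two positive constants. This is a contradiction.\qed

\subsection{Proof of Proposition~\ref{diag} for $n\leq2m$}

Here the constants may depend on $D$. Normalize so that $Y=0$ and $\rho(0)=1$,
and put $s:=|X|\leq\gamma$. Let
$$
\|f\|_*:=\sup\Bigl\{\int fu:\ u\in\Wo(\Omega),\ \|\nabla_mu\|_\Omega\leq1\Bigr\}.
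$$
The set $B(0,2)\setminus\Omega$ contains a ball of radius $1/(4D)$. Using
(\ref{sob}) and a cut-off function in $C_0^\infty(B(0,1))$, we find that, for $f$
supported in $B(0,1/2)$,
\begin{equation}\label{dual}
\|f\|_*^2\sim\int_{\RR^n}|\hat f(\xi)|^2(1+|\xi|)^{-2m}\,d\xi .
\end{equation}

Let $\psi$ be the indicator of $B(0,2s)$ divided by its volume. Then
$|\hat\psi|\leq1$, $|\hat\psi(\xi)|\geq1/2$ for $|\xi|\leq c/s$, and
$\int|\hat\psi|^2\leq Cs^{-n}$. Hence $\Lambda:=\|\psi\|_*^2$ is comparable to
$\log(1/s)$ if $n=2m$, and to $1$ if $n<2m$. In both cases $\Lambda\sim\Phi(X,0)$.
Set
$$
\lambda:=\int\psi\,\GG\psi=\LL(\GG\psi,\GG\psi).
$$
By (\ref{coer}), $\kappa^3\Lambda\leq\lambda\leq\kappa^{-1}\Lambda$.

For $f\in L_2(B(0,2s))$ put $f_0:=f-\psi\int f$. Then
$$
|\hat f_0(\xi)|\leq Cs|\xi|\,s^{n/2}\|f\|_\Omega,\qquad
\|f_0\|_\Omega\leq2\|f\|_\Omega .
$$
Split the integral in (\ref{dual}) at $|\xi|=1/s$. Use the first bound for small
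$\xi$, and the second, with Plancherel's theorem, for large $\xi$. This gives
$$
\|f_0\|_*^2\leq Cs^n\|f\|_\Omega^2
\Bigl(\int_{|\xi|<1/s}\frac{s^2|\xi|^2\,d\xi}{(1+|\xi|)^{2m}}+s^{2m-n}\Bigr).
$$
The expression in parentheses is $O(1)$ if $n=2m$, and $O(s^{1/2})$ if $n<2m$.
Thus $\|f_0\|_*\leq\omega(s)\Lambda^{1/2}s^{n/2}\|f\|_\Omega$, where
$\omega(s)\to0$ as $s\to0$.

By (\ref{coer}) we have $|\int f\,\GG g|\leq\kappa^{-1}\|f\|_*\|g\|_*$. Therefore,
for $f,g\in L_2(B(0,2s))$,
$$
\Bigl|\int f\,\GG g-\lambda\int f\int g\Bigr|
=\Bigl|\int f\,\GG g_0+\Bigl(\int g\Bigr)\int f_0\,\GG\psi\Bigr|
\leq C\omega(s)\,\lambda\,s^n\|f\|_\Omega\|g\|_\Omega .
$$
If $\gamma$ is small, this implies (\ref{rank}) with $B=B(X,s/2)$, $B'=B(0,s/2)$
and $h=h'=1$. Theorem~\ref{cone}(i) and Lemma~\ref{tensor} now give
$\lambda/4\leq G(X,0)\leq4\lambda$. No smallness of $\delta$ has been used beyond
that in Sections~2 and~3.\qed

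\section{Proof of the main result}

\subsection{Proof of Theorem~\ref{T}}

{\tt Step I}: {\it Nearby points close to the boundary.} Let
$\gamma_1:=\gamma(1)$ be the number from Proposition~\ref{diag}. We claim that
there are $\delta,c_1,C>0$, independent of $D$, such that (\ref{main}) holds for
$(\delta,R)$-flat pairs whenever
$$
\gamma_1\rho(Y)<|X-Y|\leq c_1R.
$$
For such points $r(X,Y)\leq(2+2/\gamma_1)|X-Y|$.

Suppose that the claim fails with $\delta=c_1=1/k$ and $C=k$, at points $X_k,Y_k$.
Dilate so that $r(X_k,Y_k)=1$, and move to the origin a boundary point nearest to
$Y_k$. Then $R_k\to\infty$. The points $X_k,Y_k$ stay bounded and $|X_k-Y_k|$ stays
away from zero, so $\Phi(X_k,Y_k)\sim1$. By Lemma~\ref{freeze}(i), a subsequence
of the pairs converges in $\RR^n$ to a pair of type (M2). We may assume that the
points converge too. Proposition~\ref{transfer} then yields (\ref{main}) at
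$(X_k,Y_k)$ with a constant independent of $k$. This contradiction proves the
claim.

Let $\delta_0$ be the least of the finitely many bounds imposed on $\delta$ so
far. It depends only on $n$, $m$, $\kappa$, $\varepsilon$.

\vskip 0.08in
\noindent{\tt Step II}: {\it Proof of} (i). We may assume that $D\geq1$. Let
$0<|X-Y|\leq cR$, where $c:=\min\{c_1,\gamma(D)\}$. If $\rho(Y)>R$, apply
Proposition~\ref{diag} with the given $D$. If $\rho(Y)\leq R$ and
$|X-Y|\leq\gamma_1\rho(Y)$, apply it with $D=1$. The remaining points are covered
by Step~I.

\vskip 0.08in
\noindent{\tt Step III}: {\it Proof of} (ii). For $\tau\leq1$, part (i) applies
with $D=({\rm diam}\,\Omega_0+2)/R$. So only points with $|X-Y|>cR$ remain. For
these, $r(X,Y)$ and $\Phi(X,Y)$ lie between two positive constants.

Suppose that the assertion fails with $\tau=1/k$ and $C=k$, at such points
$X_k,Y_k$. By (\ref{close1}), (\ref{close2}), (\ref{ell}) and (c), the pairs
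converge in $\RR^n$ to $(\Omega_0,(-\Delta)^m)$, which is of type (M3). Along a
subsequence the points converge to distinct limits. This contradicts
Proposition~\ref{transfer}, and the theorem is proved.\qed

\subsection{Proofs of the corollaries}

Throughout this subsection $\varepsilon=1/2$.

\vskip 0.08in
\noindent{\bf Proof of Corollary~\ref{C1}.} Choose $\kappa$ so that $(-\Delta)^m$
satisfies (\ref{ell}) and (\ref{coer}) with $2\kappa$ in place of $\kappa$, and so
that its coefficients belong to ${\mathcal P}$. For $\tau\leq1/2$ the map $\Psi$
is a bi-Lipschitz homeomorphism of $\RR^n$.

Let $Z=\Psi(z)$ with $|z|=1$, and let $X=\Psi(x)\in B(Z,r)$. Then $|x-z|<2r$ and
$|(X-Z)-(x-z)|\leq2\tau r$. Moreover, $|x|<1$ exactly when
$-(x-z)\cdot z>|x-z|^2/2$. Hence (a) holds with $\nu=-z$ and $\delta=2\tau+2R$.
Fix $R:=\delta_0/4$. For small $\tau$ the pair is then $(\delta_0,R)$-flat, and
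(\ref{coer}) follows from (\ref{hardy}) and Poincar\'e's inequality. Conditions
(\ref{close1}) and (\ref{close2}) hold with $C\tau$ in place of $\tau$, so
Theorem~\ref{T}(ii) applies.

A regular $N$-gon inscribed in the unit circle is given by $|X|<1+f(X/|X|)$, with
$\sup|f|+{\rm Lip}\,f\leq C/N$. It is the image of the disc under
$\Psi(X):=X+\chi(|X|)f(X/|X|)X$, where $\chi\in C_0^\infty(0,\infty)$ is fixed and
$\chi(1)=1$.\qed

\noindent{\bf Proof of Corollary~\ref{C2}.} By Theorem~\ref{T}(i), it suffices to
show that the pair is $(\delta_0,R)$-flat for small $c$ and $R$. Condition (c)
is clear. For (b), take as $P$ the value of the leading coefficients at a point
where their distance from their mean over $\Omega\cap B(X,r)$ does not exceed its
average.

For (a), write $\partial\Omega$ locally as the graph of $\varphi$. Since
$\nabla\varphi=-{\bf n}'/{\bf n}_n$, the mean oscillation of $\nabla\varphi$ over
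small balls is at most $C(M)c$. As in \bcite{MMS}, \S3.3, put
$$
T\varphi(x,t):=\int_{\RR^{n-1}}\zeta(y)\varphi(x+ty)\,dy,
$$
where $\zeta$ is an even mollifier supported in the unit ball. Both
$\partial_tT\varphi$ and $t\nabla_x^2T\varphi$ are integrals of $\nabla\varphi$
against bounded kernels of mean zero. They are therefore bounded by $C(M)c$ for
small $t$. So $|\varphi-T\varphi(\cdot,r)|\leq C(M)cr$, and Taylor's formula for
$T\varphi(\cdot,r)$ gives
$$
|\varphi(x)-\varphi(z)-\nabla_xT\varphi(z,r)\cdot(x-z)|\leq C(M)cr,
\qquad|x-z|\leq r.
$$
This implies (a) with $\delta=C(M)c$.\qed

\noindent{\bf Proof of Corollary~\ref{C3}.} Take $\delta:=\delta_0$ for $m=2$ and
the value of $\kappa$ chosen above. Fix $j\in\{0,1\}$.

In the unit ball the first eigenvalue is simple, and its eigenfunction can be
written as $d^2K$, with $K$ continuous and positive on the closed ball. For $j=0$
this follows from (\ref{boggio}) and the Krein--Rutman theorem. For $j=1$ it is
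seen by separation of variables. The eigenfunction is radial, and its derivative
is a multiple of $t^{1-n/2}J_{n/2}(\zeta_1t)$, where $\zeta_1$ is the first
positive zero of the Bessel function $J_{n/2}$.

Suppose that domains $\Omega_k$ satisfy the hypotheses with $\tau=1/k$, and that
first eigenfunctions $u_k$, normalized by $\|\Delta u_k\|_{\Omega_k}=1$, vanish at
points $X_k\in\Omega_k$. Every function in $C_0^\infty(\Omega_0)$ is admissible in
$\Omega_k$ for large $k$, so $\limsup\mu_j(\Omega_k)\leq\mu_j(\Omega_0)$. Along a
subsequence, $X_k\to\bar X$ and $u_k\to u$ weakly in $W^2_2$ and strongly in
$W^1_2$. The limit belongs to $\mathring{W}^2_2(\Omega_0)$ and satisfies
$\|\Delta u\|_{\Omega_0}\leq1$ and $\|\nabla_ju\|^2_{\Omega_0}\geq1/\mu_j(\Omega_0)$.
It is therefore a first eigenfunction of the ball. Changing signs if necessary, we
have $u=d^2K$ as above.

Now $u_k$ is a null-solution of $\LL_k:=\Delta^2-\mu_j(\Omega_k)(-\Delta)^j$.
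The pairs $(\Omega_k,\LL_k)$ are $(\delta_0,R')$-flat for a small $R'$
independent of $k$. Apply Lemma~\ref{frames}, which does not require
(\ref{coer}). For small $s$ and large $k$ we get
$\|u_k/K(\bar X)-h_k\|_{B_k}\leq\eta\|h_k\|_{B_k}$. Hence $u_k(X_k)>0$, a
contradiction. Thus, for small $\tau$, no first eigenfunction has a zero in
$\Omega$. In particular, the eigenvalue is simple.

The inequality for $\mu_j$ now follows by an argument of G.\,Szeg\H{o} \bcite{Sz},
which we recall. Let $u>0$ be the eigenfunction and $f:=-\Delta u$, so that
$\int_\Omega f=0$. Let $f^*$ and $u^*$ be the radially non-increasing functions on
$\Omega^*$ equimeasurable with $f$ and $u$. Let $v\in\mathring{W}^1_2(\Omega^*)$
solve $-\Delta v=f^*$. Since $v$ is radial and $\int f^*=0$, it belongs to
$\mathring{W}^2_2(\Omega^*)$. Also, $\|\Delta v\|_{\Omega^*}=\|\Delta u\|_\Omega$.

Talenti's comparison theorem (\bcite{Ta}; see \bcite{Ke}, \S3.1) states that, for
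$u\geq0$, one has $u^*\leq v$. This settles the case $j=0$. For $j=1$, the
Hardy--Littlewood and P\'olya--Szeg\H{o} inequalities give
$$
\|\nabla u\|_\Omega^2=\int_\Omega fu\leq\int_{\Omega^*}f^*u^*
=\int_{\Omega^*}\nabla v\cdot\nabla u^*\leq\|\nabla v\|_{\Omega^*}\|\nabla u\|_\Omega.
$$
In both cases the Rayleigh quotient of $v$ does not exceed that of $u$.\qed

\subsection{Further comments and the sharpness of Theorem~\ref{T}}

Condition (a) cannot be replaced by a bound on the Lipschitz constant. For
$m=n=2$, Green's function is known to change sign near a rectilinear corner of
opening less than about $146^\circ$; see \bcite{CD}, \bcite{KKM}, \bcite{GGS}.
Attaching a tiny right-angled tip to a disc gives uniformly Lipschitz domains
which satisfy (\ref{close1}) with $\tau$ arbitrarily small. In these domains both
parts of the theorem fail.

The loss of $\varepsilon$ in (\ref{main}) is unavoidable, already for $m=1$. At a
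planar corner of opening $\omega$, Green's function vanishes to order $\pi/\omega$.
This number can lie on either side of $1$ while $\delta$ is arbitrarily small.

Some restriction on the frozen symbols in (b) is necessary. There are real
elliptic operators of higher order with constant coefficients whose fundamental
solution changes sign in every neighbourhood of the pole \bcite{GRoS}. The special
form of the arrays in ${\mathcal P}$ was used only to obtain (\ref{model}).
Theorem~\ref{cone} therefore holds for all real elliptic frozen symbols.

Finally, $\delta_0$ and $\tau$ were obtained by compactness. The proof gives no
numerical value for them, and in particular none for the number of sides in
Corollary~\ref{C1}.

\end{document}
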